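\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

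\title{$\A^1$-connected open surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth complex surfaces, proper or not, which are $\A^1$-connected in the sense of Morel-Voevodsky. They are exactly the simply connected surfaces with no logarithmic pluri-forms.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Morel and Voevodsky \cite{MV} attach to a smooth variety $U$ a sheaf $\pi_0^{\A^1}(U)$ of connected components. The variety is \emph{$\A^1$-connected} if this sheaf is a point. Asok and Morel \cite{AM} take this condition as the starting point of a classification of varieties up to $\A^1$-homotopy. When $U$ is proper, they show that it is detected by chains of rational curves over the extensions of the ground field, and they deduce the following.

\begin{thm}[\cite{AM}]\label{thm:AM}
A smooth projective complex surface is $\A^1$-connected if and only if it is rational.
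\end{thm}

Much less is known for open varieties, where $\A^1$-connectedness is not a birational property. Choudhury and Roy \cite{CR} prove that an $\A^1$-connected affine complex surface has log Kodaira dimension $-\infty$. This is the main step in their characterization of $\A^2$ by $\A^1$-contractibility. Choudhury, Mandal and Roy \cite{CMR} prove that $\pi_0^{\A^1}$ of a smooth affine complex surface is $\A^1$-invariant, and they study the $\A^1$-homotopy types of affine surfaces with an $\A^1$-fibration. To our knowledge, no criterion for $\A^1$-connectedness of arbitrary open surfaces has been available.

Write $U=X-D$, with $X$ smooth and projective and $D$ a simple normal crossing divisor. Following \cite{Zhu}, we call $U$ \emph{log rationally connected} if two general points lie on the image of a morphism $\A^1\to U$. This property is also called $\A^1$-connectedness in \cite{CZ}, but we reserve that word for the homotopical notion. Our main result extends Theorem \ref{thm:AM} to all smooth surfaces.

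\begin{thm}\label{thm:main}
Let $U=X-D$ be a smooth complex surface. The conditions below are equivalent:
\begin{enumerate}
\item $U$ is $\A^1$-connected;
\item $U$ is simply connected and log rationally connected;
\item $U$ is simply connected and $H^0(X,\Omega^1_X(\log D)^{\otimes m})=0$ for all $m\ge1$;
\item $U$ is simply connected, $\kappa(X,D)=-\infty$ and $H^0(X,S^{12}\Omega^1_X(\log D))=0$.
\end{enumerate}
\end{thm}

Zhu \cite[Theorem 1.2]{Zhu} proves that (2), (3) and (4) are equivalent, even with the words ``simply connected'' removed. What we prove is their equivalence with (1).

\begin{corollary}\label{cor}{\ }
\begin{enumerate}
\item The smooth locus of a log del Pezzo surface is $\A^1$-connected if and only if it is simply connected.
\item A smooth simply connected surface which receives a dominant morphism from a smooth $\A^1$-connected variety is $\A^1$-connected.
\item Blowing up or deleting a point does not change whether a smooth surface is $\A^1$-connected.
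\end{enumerate}
\end{corollary}

The implication $(1)\Rightarrow(3)$ is the easy one, because logarithmic tensors form an $\A^1$-invariant sheaf. For the converse, the idea is that a rational curve may be allowed to meet $D$ many times. By Nisnevich gluing it still defines a homotopy in $U$, provided that each of its punctured germs is homotopic to a germ which extends. So the task is to contract punctured germs. The log minimal model program leaves three cases. In the log ruled case we use the Platonic base change of \cite{Zhu}, and in the Platonic case the Riemann existence theorem. The main case is that of a log del Pezzo surface of Picard number one, where no useful fibration need exist. There we contract germs over $\C$ by an analytic construction, and we pass to germs over other fields by smoothing combs on a stack.

\begin{remark}{\ }
\begin{enumerate}
\item In their counterexample to a conjecture of Miyanishi, Keel and McKernan \cite[\S21]{KM} construct a log del Pezzo surface whose smooth locus is simply connected and is not log ruled. By Corollary \ref{cor} it is $\A^1$-connected. Thus an $\A^1$-connected surface need not contain a cylinder.
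\item For log ruled surfaces, the criterion can be read off from the multiplicities in the fibers. See Proposition \ref{prop:ruled}. It is not determined by $\kappa(X,D)$ and the homotopy type of $U(\C)$, even when $U$ is affine. See Proposition \ref{prop:example}.
\item Our homotopies are glued from Nisnevich local pieces, like the ghost homotopies of Balwe-Hogadi-Sawant \cite{BHS}. We do not claim that the surfaces in Theorem \ref{thm:main} are connected by chains of affine lines over every extension of $\C$.
\end{enumerate}
\end{remark}

\begin{notation}
Varieties are irreducible and complex unless another ground field is named. All fields contain $\C$, and all morphisms are over $\C$. A surface is \emph{log ruled} if it contains an open cylinder $T_0\times\A^1$. A \emph{log del Pezzo surface} is a normal projective surface with quotient singularities and ample anticanonical class. A morphism $g$ from $\P^1$ to a smooth variety or stack $V$ is \emph{free} if $g^*T_V$ is globally generated, and \emph{very free} if $g^*T_V$ is ample. Such a curve always lies entirely in $V$. We use their standard deformation theory \cite[II.3]{Kollar-book}.
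\end{notation}

\section{$\A^1$-connected components}

Let $U$ be a smooth variety. For a field $F$, put $P(F)=\pi_0^{\A^1}(U)(F)$, defined as a colimit over the smooth $\C$-subalgebras of $F$. We write $[x]\in P(F)$ for the class of $x\in U(F)$. All rational points of a morphism $\A^1_F\to U$ or $\P^1_F\to U$ have the same class. We recall two facts. The map $U(F)\to P(F)$ is onto \cite[\S2, Cor. 3.22]{MV}. If $P(F)$ is a point for every finitely generated $F$, then $U$ is $\A^1$-connected \cite[Lemma 6.1.3]{Morel}.

\begin{notation}
A point of $U(F)$ is \emph{null} if it has the same class as a point of $U(\C)$. Let $\cO_F$ be the henselization of $F[z]$ at $z=0$, and let $\cK_F$ be its fraction field. A \emph{germ} over $F$ is a point of $U(\cK_F)$. It is \emph{removable} if it has the same class in $P(\cK_F)$ as a point of $U(\cO_F)$. Null germs are removable.

We view $f\in U(F(t))$ as a rational map from $\P^1_F$. At a closed point $c$, a choice of local parameter gives a germ $f_c$ over the residue field $\kappa(c)$. Whether $f_c$ is null or removable does not depend on this choice.
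\end{notation}

\begin{lemma}\label{lem:glue}{\ }
\begin{enumerate}
\item Let $g\in U(\cO_F)$ and $x\in U(F)$. If $[g]=[x]$ in $P(\cK_F)$, then $[g(0)]=[x]$ in $P(F)$. In particular, $P(F)\to P(\cK_F)$ is injective.
\item Let $f\in U(F(t))$ and $c_0\in\P^1(F)$. Assume that $f_c$ is removable for every closed point $c\ne c_0$. Then $[f]$ comes from $P(F)$. If $F=\C$, or if the germ of $f$ at some rational point is null, then $f$ and all of its germs are null.
\item If the generic point of $U$ is null, then $U$ is $\A^1$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cL$ be the Nisnevich local and $\A^1$-local replacement of $U$, so that $P(F)=\pi_0\cL(\Spec F)$. Suppose that $f:\A^1_F-Z\to U$ is a morphism, with $Z$ finite, and that for each $c\in Z$ we have $g_c\in U(\cO_{\kappa(c)})$ with $[g_c]=[f_c]$. By Nisnevich descent and passage to the limit, $\cL(\A^1_F)$ is the homotopy fiber product of
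$$\cL(\A^1_F-Z)\longrightarrow\prod_{c\in Z}\cL(\Spec\cK_{\kappa(c)})\longleftarrow\prod_{c\in Z}\cL(\Spec\cO_{\kappa(c)}).$$
So $f$ and the $g_c$ are, up to homotopy, restrictions of one element of $\cL(\A^1_F)\simeq\cL(\Spec F)$. Hence a single class in $P(F)$ induces $[f]$ and every $[g_c(0)]$. Taking $f=x$ and $Z=\{0\}$ gives (1). Placing $c_0$ at infinity gives the first claim of (2). The second claim is then clear if $F=\C$, and otherwise follows from the injectivity in (1).

For (3), suppose that the generic point has the class of $u\in U(\C)$. Any point of the scheme $U$ is reached from the generic point by a chain of specializations, given by a regular system of parameters. Each step is a discrete valuation ring whose henselization has the form $\cO_\kappa$. By (1), every point of $U$ has the class of $u$. Therefore $P(F)$ is a point for all $F$.
\end{proof}

For a smooth variety $Y$ with a log smooth compactification $(\overline Y,\partial)$, put
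$$\cT^m(Y)=H^0(\overline Y,\Omega^1_{\overline Y}(\log\partial)^{\otimes m}).$$
This space does not depend on the compactification and is contravariant in $Y$ \cite[Ch. 11]{Iitaka}.

\begin{lemma}\label{lem:log}
Let $Y'\to Y$ be an \'etale morphism of smooth varieties and let $\omega\in H^0(Y,(\Omega^1_Y)^{\otimes m})$. If the pullback of $\omega$ lies in $\cT^m(Y')$, then $\omega\in\cT^m(Y)$. In particular, $\cT^m$ is unchanged by deleting a closed subset of codimension at least two.
\end{lemma}

\begin{proof}
Extend the morphism to log smooth compactifications. Each component of $\partial$ is dominated by a component of $\partial'$. At the generic point of the latter, the pullback of $\Omega^1(\log\partial)$ equals $\Omega^1(\log\partial')$, since the characteristic is zero. So $\omega$ is a section of $\Omega^1(\log\partial)^{\otimes m}$ in codimension one, hence everywhere.
\end{proof}

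\begin{proposition}\label{prop:necessary}
Let $U$ be a smooth $\A^1$-connected variety of any dimension. Then $\cT^m(U)=0$ for all $m\ge1$, and every finite \'etale cover of $U$ is trivial.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:log}, $\cT^m$ is a Nisnevich sheaf. The log cotangent bundle of $Y\times\A^1\subset\overline Y\times\P^1$ is the sum of the pullbacks of $\Omega^1_{\overline Y}(\log\partial)$ and $\cO_{\P^1}(-1)$. Thus $\cT^m(Y\times\A^1)=\cT^m(Y)$. An $\A^1$-invariant sheaf is $\A^1$-local, so every map $U\to\cT^m$ factors through $\pi_0^{\A^1}(U)=\Spec\C$. Since $\cT^m(\Spec\C)=0$, the first claim follows.

The second claim is in \cite[\S4]{AM}. For a finite group $G$, the space $B_{\text{\'et}}G$ is $\A^1$-local \cite[\S4, Prop. 3.1]{MV}. So the generic fiber of a $G$-torsor on $U$ is induced from a fiber over a complex point, and is trivial.
\end{proof}

\section{Log minimal model program}

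We need the structure theory of open surfaces in the form of two theorems. The first is due to Miyanishi-Tsunoda \cite{MT1,MT2}.

\begin{thm}[{\cite[Ch. 2, Thm 5.1.2]{Miyanishi}}]\label{thm:MT}
Let $U=X-D$ be a smooth surface with $\kappa(X,D)=-\infty$. Assume that $U$ is not log ruled and that the intersection matrix of $D$ is not negative definite. Then $U$ contains an open subset isomorphic to the complement of a finite set in a Platonic fiber space $(\A^2-0)/G$. Here $G\subset GL(2,\C)$ is finite and acts freely on $\A^2-0$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.6]{KM}}]\label{thm:KM}
The smooth locus of a log del Pezzo surface is rationally connected. In particular, it contains a very free rational curve.
\end{thm}

\begin{lemma}\label{lem:cases}
If $\kappa(X,D)=-\infty$, then one of the following holds:
\begin{enumerate}
\item[(a)] $U$ is log ruled;
\item[(b)] $U$ contains the complement of a finite set in $(\A^2-0)/G$, with $G$ as above;
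\item[(c)] there is a birational morphism from $X$ to a log del Pezzo surface $S$ of Picard number one which contracts $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $(K_X+D)$-minimal model program \cite[Theorem 3.47]{Kollar-Mori}, with abundance for surfaces, gives a birational morphism to a dlt Mori fiber space $(X^*,D^*)$. The complement $U_0$ of a suitable finite set in $X^*-D^*$ is an open subset of $U$. If the base is a curve, a general fiber is a $\P^1$ meeting $D^*$ at most once, and (a) holds. Otherwise $\rho(X^*)=1$ and $-(K_{X^*}+D^*)$ is ample. If $D^*=0$, we have (c). If $D^*\neq0$, then $U_0$ has log Kodaira dimension $-\infty$, and its boundary supports the pullback of the ample divisor $D^*$. Theorem \ref{thm:MT} for $U_0$ gives (a) or (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 1.2]{Zhu}, it is enough to compare (1) and (3). Assume (1). Proposition \ref{prop:necessary} gives the vanishing in (3), so $U$ is log rationally connected by the same theorem. Then $\pi_1(U)$ is finite \cite[Cor. 7.9]{KM}, and it is trivial by Proposition \ref{prop:necessary}. Conversely, (3) implies $\kappa(X,D)=-\infty$. The three cases of Lemma \ref{lem:cases} are treated in Propositions \ref{prop:ruled}, \ref{prop:platonic} and \ref{prop:dP}.
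\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from Theorems \ref{thm:main} and \ref{thm:KM}. For (2), pullback by a dominant morphism is injective on $\cT^m$, and Proposition \ref{prop:necessary} applies to the source. For (3), both operations preserve $\pi_1$ and $\cT^m$.
\end{proof}

\section{Log ruled case}

Let $T_0\times\A^1\subset U$ be an open cylinder. If $T_0$ is not rational, then $\cT^1(U)\ne0$, and both (1) and (3) of Theorem \ref{thm:main} fail. So assume that $T_0\subset\P^1$. The projection extends to a morphism $U'\to\P^1$, where $U-U'$ is finite.

\begin{notation}
For $p\in\P^1$, consider the multiplicities of the components of the fiber of $U'$ over $p$. Let $d_p$ be their minimum and $g_p$ their greatest common divisor. If the fiber is empty, put $d_p=\infty$ and $g_p=0$. These are the two kinds of multiplicity considered by Campana \cite{Campana}.
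\end{notation}

\begin{proposition}\label{prop:ruled}
The conditions below are equivalent:
\begin{enumerate}
\item $U$ is $\A^1$-connected;
\item $U$ has no nontrivial finite \'etale cover, and $\cT^m(U)=0$ for all $m\ge1$;
\item $\sum_p(1-1/d_p)<2$, and for some coordinate on $\P^1$ we have $\gcd(g_0,g_\infty)=1$ and $g_p=1$ for all $p\ne0,\infty$.
\end{enumerate}
\end{proposition}

\noindent\emph{Proof.}
Proposition \ref{prop:necessary} gives $(1)\Rightarrow(2)$. Assume (2). The inequality is obtained as in \cite[\S3]{Zhu}. If it fails, then $m(K_{\P^1}+\sum(1-1/d_p)p)$ has a nonzero section for some $m\geq1$. Along a fiber component of multiplicity $e\ge d_p$, its pullback has order at least
$$m(e-1)-em(1-1/d_p)\ge0.$$
So the pullback is regular on $U'$. It is logarithmic on a smaller cylinder, and it lies in $\cT^m(U)$ by Lemma \ref{lem:log}, a contradiction.

The inequality leaves two possibilities. Either $d_p>1$ for at most two points, and $d_p=\infty$ for at most one. Or $d_p>1$ for exactly three points, and these values form a Platonic triple $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Every Platonic triple is the branching type of a Galois cover $\P^1\to\P^1$.

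Consider a connected cover of $\P^1$ whose ramification indices over each $p$ divide $g_p$. By Abhyankar's lemma and purity, it induces a connected \'etale cover of $U$ of the same degree. So it is trivial. If three of the $g_p$ differed from $1$, they would form a Platonic triple, which is thus excluded. The cyclic covers show that the remaining two are coprime. This proves (3).

Now assume (3). For $p\in\P^1$, let $N_p$ be the set of integers $k\ge1$ such that the germ $(t(z),0)\in(T_0\times\A^1)(\cK_\C)$ is removable when $t(z)$ meets $p$ with order $k$. Any two such $t(z)$ differ by an automorphism of $\cO_\C$, so the choice does not matter. The set $N_p$ is closed under taking multiples. It contains the multiplicity of each fiber component over $p$. Indeed, a general curve transversal to the component gives a germ $(t(z),y(z))$ which extends over $\cO_\C$, and this germ has the same class as $(t(z),0)$.

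\begin{lemma}\label{lem:last}
Let $\varphi:\P^1\to\P^1$ be nonconstant, with ramification index $e_\varphi(c)$ at $c$. If $e_\varphi(c)\in N_{\varphi(c)}$ for all $c$ with at most one exception, then there is no exception, and $(\varphi,0)$ is null.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:glue}(2) to $f=(\varphi,0)$.
\end{proof}

\begin{lemma}\label{lem:gcd}
For every $p$, the set $N_p$ is nonempty and contains its greatest common divisor.
\end{lemma}

\begin{proof}
There is a Galois cover $\pi:\P^1\to\P^1$ whose ramification index $n_q$ over $q$ is a multiple of $d_q$ whenever $d_q<\infty$. It is cyclic in the first of the two possibilities above and Platonic in the second, as in \cite[\S3]{Zhu}. If some $d_q=\infty$, we take $\pi$ totally ramified over $q$. By Lemma \ref{lem:last}, $n_q\in N_q$ for every $q$.

Fix $p$ and put $n=n_p$. We may assume $n>1$. The stabilizer of a point over $p$ is cyclic of order $n$. Choose a coordinate $y$ which vanishes at this point and on which the stabilizer acts by rotations. Then $\pi(y)=\psi(y^n)$ for a rational function $\psi$ with $\psi(0)=p$, and
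$$e_\psi(0)=1,\qquad e_\psi(v)=n_{\psi(v)}\ \text{ for }v\in\C^*,\qquad n\,e_\psi(\infty)=n_{\psi(\infty)}.$$
Let $r=\gcd N_p$. There are $b_1,\dots,b_l\in N_p$, not necessarily distinct, such that $n$ divides $r+\sum b_i$. Choose distinct $s_i\in\C^*$ and put
$$\varphi(s)=\psi\Big(s^r\prod_i(s-s_i)^{b_i}\Big).$$
The index of $\varphi$ at $s_i$ is $b_i\in N_p$. At every other point $c\ne0$, including $\infty$, it is a multiple of $n_{\varphi(c)}$. At $0$ it equals $r$. Lemma \ref{lem:last} gives $r\in N_p$.
\end{proof}

We can now finish the proof of Proposition \ref{prop:ruled}. By Lemma \ref{lem:gcd}, $N_p$ consists of the positive multiples of an integer $r_p$, which divides $g_p$. So $r_p=1$ for $p\ne0,\infty$. Applying Lemma \ref{lem:last} to $s^{r_0}$ and $s^{r_\infty}$ gives $r_0=r_\infty$. This integer divides $\gcd(g_0,g_\infty)=1$. Hence Lemma \ref{lem:last} applies to the identity map, and $(t,0)$ is null. The generic point $(t,y)$ of $U$ has the same class, so $U$ is $\A^1$-connected by Lemma \ref{lem:glue}(3).\qed

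\section{Platonic case}

In this section, $G\subset GL(2,\C)$ is a finite group acting freely on $\A^2-0$.

\begin{proposition}\label{prop:platonic}
Suppose that $U$ contains an open subset $V=(\A^2-\Sigma)/G$, where $\Sigma$ is a finite $G$-stable set containing $0$. If $U$ is simply connected, then it is $\A^1$-connected.
\end{proposition}

We begin with a lemma on torsors, which is used again in Section \ref{sec:dP}. Call a $G$-torsor over $\cK_F$ \emph{cyclic} if it is induced from a cyclic subgroup. Such a torsor is given by extracting a root of an element $uz^i$, with $u\in F^*$ and $i\ge1$. So it is the pullback of a torsor over $\cK_\C$ along the local homomorphism
\begin{equation}\label{eq:cyclic}
\cO_\C\to\cO_F,\qquad z\mapsto uz^i.
\end{equation}

\begin{lemma}\label{lem:torsor}
Let $\tau$ be a $G$-torsor over $\cK_F$. There are a finite set $Z\subset\P^1(F)$ with at least two points, a point $c\in Z$, and a $G$-torsor on $\P^1_F-Z$, whose germ at $c$ is $\tau$ and whose germs at the other points of $Z$ are cyclic.
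\end{lemma}

\begin{proof}
If $\tau$ is cyclic, extract the same root of $ut^i$ on $\Gm$ and take $Z=\{0,\infty\}$. So suppose that $\tau$ is not cyclic.

An abelian subgroup of $G$ acts faithfully on a common eigenline, so it is cyclic. In particular, the centralizer of a nonscalar element is cyclic. The absolute Galois group of $\cK_F$ is $\widehat\Z\times\operatorname{Gal}(\overline F/F)$, and its inertia subgroup $\widehat\Z$ is central. It follows that every torsor with nonscalar inertia is cyclic. Hence the inertia of $\tau$ lies in the group $\mu_m$ of scalars in $G$. That is, $\tau$ is the twist of a torsor $\tau_0$ over $F$ by the $\mu_m$-torsor of $m$-th roots of some $z^i$.

The group $G/\mu_m$ is not cyclic, for otherwise $G$ would be abelian. So the cover $\P^1\to\P^1/G\cong\P^1$ has three branch points, say $0,1,\infty$. Over their complement $T$, the surface $(\A^2-0)/G$ is a torsor under $\Gm/\mu_m\cong\Gm$, and we identify it with $T\times\Gm$. It carries the $G$-torsor induced by $\A^2-0$. Multiplying a point by $u\in\Gm$ twists its fiber by the $m$-th roots of $u$.

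By Hilbert's Theorem 90, the twist of $\A^2$ by $\tau_0$ is a vector space. A general vector in it gives a point $(c,u)\in(T\times\Gm)(F)$ with fiber $\tau_0$. Pull back the $G$-torsor along
$$t\mapsto(t,u(t-c)^i),$$
and take $Z=\{0,1,\infty,c\}$. The germ at $c$ is $\tau$. The induced $G/\mu_m$-torsor is $\P^1\to\P^1/G$. So the inertia at $0$, $1$ and $\infty$ is nonscalar, and the germs there are cyclic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:platonic}]
A point of $V(F)$ determines a $G$-torsor over $F$. The points with torsor $\tau$ are the images of the rational points of the twist of $\A^2-\Sigma$ by $\tau$. This twist is the complement of a finite set in a two dimensional vector space. It has rational points, and any two are joined by a chain of two lines. Thus every torsor occurs, and the class of a point of $V(F)$ depends only on its torsor. We may therefore speak of null torsors.

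Let $N$ be the set of $g\in G$ such that the torsor over $\cK_\C$ with monodromy $g$ is null. It contains $1$ and is closed under conjugation. Let $g_1,g_2\in N$. By the Riemann existence theorem, there is a torsor on $\P^1-\{0,1,\infty\}$ with local monodromies $g_1$, $g_2$ and $(g_1g_2)^{-1}$. Apply Lemma \ref{lem:glue}(2) to a point of $V(\C(t))$ with this torsor. We get $(g_1g_2)^{-1}\in N$. So $N$ is a normal subgroup.

Let $g$ be the monodromy around a curve in $U-V$. A transversal germ shows that the torsor over $\cK_\C$ with monodromy $g$ is removable. Extending this torsor to $\Gm$ and using Lemma \ref{lem:glue}(2) again, we get $g\in N$. By purity, $(\A^2-\Sigma)/N\to V$ extends to a connected \'etale cover of $U$. Hence $N=G$. By \eqref{eq:cyclic}, all cyclic torsors over all $\cK_F$ are null.

Let $\tau$ be any torsor over $\cK_F$. Choose $f\in V(F(t))$ whose torsor is the one given by Lemma \ref{lem:torsor}. At a closed point $b\notin Z$, the torsor of $f_b$ is unramified. So $f_b$ has the class of a point of $V(\kappa(b))$ and is removable. At the points of $Z-\{c\}$, the germs are null. By Lemma \ref{lem:glue}(2), $\tau$ is null. In particular, the generic point of $U$ becomes null over $\cK_{\C(U)}$. We conclude by Lemma \ref{lem:glue}(1) and (3).
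\end{proof}

\section{Capping a disc}

In this section we complete a punctured holomorphic disc to a rational curve. The principle is that topological data can be made holomorphic by inserting many rational curves. It appears in the work of Gournay \cite{Gournay}, and was developed by Du-Guo-Xie \cite{DGX} and Wu \cite{Wu} for proper rationally connected fibrations. We need an open target and a disc which runs off to the boundary, so we give a full proof. The gluing in Step 2 is a simple case of Forstneri\v{c}'s gluing of sprays \cite[Ch. 5]{Forstneric}. Let $B_r\subset\C^n$ be the ball of radius $r$ about $0$, and let $S^1=\{|z|=1\}$.

\begin{proposition}\label{prop:cap}
Let $V$ be a smooth variety of dimension $n$, each point of which lies on a very free rational curve. Let $B\subset\C^n$ be a ball about $0$, and let
$$\Phi:\{0<|z|<2\}\times B\to V$$
be holomorphic. Assume that $\partial_w\Phi(z,0)$ is invertible for $z\in S^1$, and that the loop $\Phi(\cdot,0)|_{S^1}$ is contractible in $V$. Then there are a ball $B'$ and a holomorphic map $\Psi:(\P^1-0)\times B'\to V$ such that
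\begin{enumerate}
\item $\Psi(z,w)=\Phi(z,\alpha(z,w))$ for $0<|z|<1/2$, where $\alpha$ is a holomorphic map from $\{|z|<1/2\}\times B'$ to $B$;
\item $\Psi(\infty,\cdot)$ is an open embedding.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Moving the boundary loop.} A \emph{local family} is a holomorphic map $\varphi:\Omega\times\P^1\to V$ with $\varphi(x,0)=x$, where $\Omega\subset V$ is open in the classical topology. Write $\varphi_s=\varphi(\cdot,s)$, and call the vector field $\partial_s\varphi|_{s=0}$ its velocity.

Let $g$ be a very free curve with $g(0)=x_0$. Since $H^1(g^*T_V(-2))=0$, the map $\Hom(\P^1,V)\to T_V$ given by the derivative at $0$ is a submersion at $g$. So there are $n$ local families near $x_0$ whose velocities form a frame. Replacing $s$ by $u(x)s$, where $u$ is holomorphic and nowhere zero, multiplies the velocity by $u$. Therefore velocities span the space of $1$-jets of vector fields at $x_0$. Equivalently, their lifts to the frame bundle $\Fr(V)$ span its tangent space at each frame over $x_0$.

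By the inverse function theorem, each frame has a neighborhood $W$, with local families $\varphi^1,\dots,\varphi^l$, such that
$$\lambda'=(\varphi^l_{s_l}\circ\dots\circ\varphi^1_{s_1})_*\lambda\qquad\text{for all }\lambda,\lambda'\in W.$$
Here the $s_j$ are holomorphic functions of $(\lambda,\lambda')$ vanishing on the diagonal.

A \emph{move} replaces a smooth loop $\lambda:S^1\to\Fr(V)$ by a loop of frames $(\varphi_{h(z)})_*\lambda(z)$. Here $h:S^1\to\C$ is smooth and supported in the interior of a closed arc $I\neq S^1$, the set $\lambda(I)$ lies over the domain $\Omega$ of $\varphi$, and nothing changes outside $I$. A homotopy of loops can be cut into finitely many steps, each taking place over a short arc and inside one $W$. So homotopic loops in $\Fr(V)$ differ by finitely many moves.

Consider the loop $\lambda_0(z)=(\Phi(z,0),\partial_w\Phi(z,0))$. By assumption it is homotopic to a loop in a single fiber $GL(n,\C)$. The boundary map $\pi_2(V)\to\pi_1(GL(n,\C))=\Z$ is $\pm c_1(V)$, and it is nonzero on a very free curve. So, in a chart centered at some point of $V$, the loop $\lambda_0$ is homotopic to
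$$(0,A(z)),\qquad A(z)=\operatorname{diag}(z^{-k},1,\dots,1),$$
for some $k\ge0$. Choose moves $(\varphi_i,h_i)$, $1\le i\le N$, leading from $\lambda_0$ to this loop. Put
$$G_0=\Phi,\qquad G_i(z,w)=\varphi_i(G_{i-1}(z,w),h_i(z))\qquad(z\in S^1).$$
Fix $r>0$ so small that all these formulas make sense on $S^1\times B_{2r}$, that every $G_i(z,\cdot)$ embeds $B_{2r}$, and that $G_N$ takes values in the chart. The $G_i$ are smooth, they are holomorphic in $w$, and
$$G_N(z,w)=A(z)w+O(|w|^2).$$

\emph{Step 2. Making the moves holomorphic.} Call a holomorphic map $H:\{0<|z|<1+\eta\}\times B_\rho\to V$, with $\eta>0$ arbitrary, \emph{admissible} if it has the form required in (1). We claim that for every $i$ and every $\rho<2r$, the map $G_i$ is a $C^1$ limit on $S^1\times B_\rho$ of admissible maps.

This is clear for $i=0$. For the induction, write $\varphi,h,I,\Omega$ for the data of the $i$-th move, and fix $\rho<\rho_1<\rho_2<\rho_3<2r$. Let $H$ be admissible on $B_{\rho_3}$ and close to $G_{i-1}$. Then for $z$ near $I$, the map $H(z,\cdot)$ embeds $\overline B_{\rho_2}$ into $\Omega$. It is enough to approximate $\varphi(H(z,w),h(z))$ for this fixed $H$. Choose smoothly bounded topological discs $I\subset\Delta_0\Subset\Delta_1$, with $\overline\Delta_1$ inside this neighborhood of $I$ and inside $\{1/2<|z|<1+\eta\}$. Let $R=\Delta_1-\overline\Delta_0$.

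There are rational functions $h_\nu$ which tend to $h$ in $C^1(S^1)$ and to $0$ uniformly on $\overline R$. To see this, let
$$C(z)=\frac1{2\pi i}\int_{S^1}\frac{h(\zeta)}{\zeta-z}\,d\zeta,$$
which is holomorphic off the support of $h$. For $\theta<1$ close to $1$, the function $C(\theta z)-C(z/\theta)$ is holomorphic near $S^1\cup\overline R$. On $S^1$ it is the Abel mean of the Fourier series of $h$. As $\theta\to1$, it tends to $h$ in $C^1(S^1)$ and to $0$ on $\overline R$. Now apply Runge's theorem.

The map $\varphi(H(z,w),h_\nu(z))$ is holomorphic on $\Delta_1\times B_{\rho_2}$, including at the poles of $h_\nu$, because $\varphi$ is defined on $\Omega\times\P^1$. For large $\nu$ we have, on $R\times B_{\rho_1}$,
$$\varphi(H(z,w),h_\nu(z))=H(z,w+c_\nu(z,w)),$$
where $c_\nu$ is holomorphic and tends to $0$ uniformly.

Cauchy's formula writes each $u\in H^\infty(R)^n$ as $L_0u-L_1u$, where $L_0$ and $L_1$ are bounded linear operators with values in $H^\infty(\P^1-\overline\Delta_0)^n$ and $H^\infty(\Delta_1)^n$. For $w\in B_\rho$ and large $\nu$, the Cauchy estimates show that
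$$u\mapsto c_\nu(z,w+L_1u)$$
is a contraction of a small ball in $H^\infty(R)^n$. Its fixed point $u$ depends holomorphically on $w$, and tends to $0$ uniformly as $\nu\to\infty$. Since $w+L_1u+c_\nu(z,w+L_1u)=w+L_0u$, the two formulas
$$H_\nu(z,w)=\begin{cases}\varphi(H(z,w+L_1u),h_\nu(z)),&z\in\Delta_1,\\ H(z,w+L_0u),&z\notin\overline\Delta_0\end{cases}$$
agree on $R$. They define admissible maps, which tend to $\varphi(H,h)$ in $C^1$ on $S^1\times B_\rho$. This proves the claim.

\emph{Step 3. Closing up.} Let $H_\nu$ be admissible maps tending to $G_N$ in $C^1$ on $S^1\times B_r$. For large $\nu$ their restrictions to $S^1\times B_r$ take values in the chart. Let $\cW$ be the Banach algebra of absolutely convergent Fourier series on $S^1$. Let $\Pi$ be the projection onto the subalgebra $\cW_+$ of series with no negative terms. For $u\in\cW_+^n$ put
$$\Theta_\nu(u)=\Pi\,H_\nu(z,A(z)^{-1}u(z))\in\cW_+^n.$$
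Expand $H_\nu$ in powers of $w$, and use the Cauchy estimates and the continuous inclusion $C^1(S^1)\subset\cW$. We find that the $\Theta_\nu$ are holomorphic on a ball independent of $\nu$. They converge uniformly there to the map defined by $G_N$, which has the form $u+O(\|u\|^2)$. So for large $\nu$, the map $\Theta_\nu$ has a holomorphic inverse near $0$, with values as close to $0$ as we like.

For a small constant $w\in\C^n$, let $u_w=\Theta_\nu^{-1}(w)$ and
$$\Psi(z,w)=H_\nu(z,A(z)^{-1}u_w(z)),\qquad0<|z|\le1.$$
As $k\ge0$, the function $A^{-1}u_w$ is holomorphic in the unit disc, so (1) holds. On $S^1$ we have $\Psi=w+\sum_{j<0}a_j(w)z^j$, and this series has small norm in $\cW^n$. It therefore extends $\Psi$ to $|z|\ge1$, with values in the chart. The extension is holomorphic across $S^1$ by Morera's theorem, and $\Psi(\infty,w)=w$.
\end{proof}

\section{Log del Pezzo case}\label{sec:dP}

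\begin{proposition}\label{prop:dP}
Suppose that there is a birational morphism from $X$ to a log del Pezzo surface $S$ of Picard number one which contracts $D$. If $U$ is simply connected, then it is $\A^1$-connected.
\end{proposition}

Let $V_0\subset S$ be the complement of a finite set, chosen so that it is identified with an open subset of $U$. By Theorem \ref{thm:KM}, and since a general deformation of a very free curve avoids a given finite set, $V_0$ contains a very free curve. The union $V$ of the very free curves in $V_0$ is open. Since $\rho(S)=1$, every curve on $S$ meets these curves. So $S-V$ is finite.

\begin{notation}
For $p\in S-V$, write the henselization of $S$ at $p$ as $Y/G_p$. Here $Y$ is the henselization of $\A^2$ at $0$, and the finite group $G_p\subset GL(2,\C)$, possibly trivial, acts freely outside $0$. Let $\pi_p:(\C^2,0)\to(S,p)$ be the corresponding analytic quotient map. Let $\cS\to S$ be the smooth proper Deligne-Mumford stack which is $V$ over $V$ and $[Y/G_p]$ near $p$. Rational curves on this stack were used by Xu \cite{Xu}.

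A germ $x\in V(\cK_F)$ extends to a point of $S(\cO_F)$. It is \emph{centered at $p$} if the closed point maps to $p$. In that case, pulling back $Y-0$ gives a $G_p$-torsor $\tau(x)$ over $\cK_F$.
\end{notation}

The first two lemmas are applications of Proposition \ref{prop:cap}. In them, $\delta>0$ is small and the ball $B$ is much smaller.

\begin{lemma}\label{lem:cyclic}
Every cyclic $G_p$-torsor over $\cK_F$ is the torsor of some null germ centered at $p$.
\end{lemma}

\begin{proof}
Let $V'\supset V$ be the union of the very free curves in $U$, an open set. We first show that $U-V'$ is finite. The group $\pi_1(V)$ is finite. Indeed, the very free curves through a fixed point give a dominant morphism $M\times\P^1\to V$, with $M$ smooth, which contracts $M\times\{0\}$. The image of $\pi_1(M\times\P^1)$ is then both trivial and of finite index. Let $N=|\pi_1(V)|$.

Suppose that $U-V'$ contains a curve, and let $e$ be a general point of it. Choose coordinates $(x_1,x_2)$ on $U$ centered at $e$ in which $U-V=\{x_1=0\}$. Proposition \ref{prop:cap} applies to $V$ and
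$$\Phi(z,w)=(z^N(\delta+w_1),\,zw_2).$$
By property (1), $\Psi$ extends to a family $\P^1\times B'\to U$ which maps $\{0\}\times B'$ to $e$. Let $g=\Psi(\cdot,0)$. The derivatives of $\Psi$ in $w$ are sections of $g^*T_U$ which vanish at $0$ and generate the fiber at $\infty$. So $g$ is very free and $e\in V'$, a contradiction. Thus $U-V'$ is finite, and $V'$ is simply connected.

By \eqref{eq:cyclic}, it is enough to prove the lemma for $F=\C$. Let $\gamma\in G_p$ be the monodromy of the torsor. Diagonalize it, with eigenvalues $e^{2\pi ia}$ and $e^{2\pi ib}$, where $a,b$ are positive rational numbers. The map
$$\Phi(z,w)=\pi_p(z^a(\delta+w_1),\,z^bw_2)$$
is single valued and takes values in $V$. Apply Proposition \ref{prop:cap} with target $V'$. We get a holomorphic map $f=\Psi(\cdot,0):\P^1-0\to U$. Its composite with $U\to S$ extends over $0$, with value $p$, so $f$ is algebraic. By property (1), the germ $f_0$ has monodromy $\gamma$. It is null because $f$ is defined on $\P^1-0\cong\A^1$.
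\end{proof}

\begin{lemma}\label{lem:teeth}
Through every geometric point of $\cS$ there are two free curves $\P^1\to\cS$ with linearly independent tangent vectors at that point.
\end{lemma}

\begin{proof}
At a point of $V$, deform a very free curve through it. Over $p\in S-V$, let $v\in\C^2$ have norm $\delta$, and take $\Phi(z,w)=\pi_p(z(v+w))$. The boundary loop is contractible in $V$, because a punctured ball in $\C^2$ is simply connected. Proposition \ref{prop:cap} gives a family of rational curves on $S$ which, near $z=0$, lifts to $z(v+\alpha(z,w))$. So it is a family of morphisms $\P^1\to\cS$. These are free by property (2), and their tangent vectors at $0$ lie in $v+B$. Now use two independent vectors $v$.
\end{proof}

A field is \emph{large} if rational points are Zariski dense on every smooth variety over it which has one \cite{Pop}. The fields $\cK_F$ and their finite extensions are large, being henselian. The next lemma adapts Koll\'ar's smoothing of combs over large fields \cite{Kollar-local}. The teeth are used to kill obstructions as in \cite[\S2]{GHS}.

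\begin{notation}
Let $Z\subset\P^1(F)$ be finite and nonempty, and let $n,k\ge1$. Let $\cC$ be the stack of $n$-th roots of the divisor $Z$ on $\P^1_F$, and let $\cZ\subset\cC$ be the inverse image of the subscheme $kZ$. For $f:\cC\to\cS$, let $E_f$ be the direct image of $f^*T_\cS$ on $\P^1_F$. It is a vector bundle of rank two, and $H^i(\cC,f^*T_\cS(-\cZ))=H^i(\P^1_F,E_f(-kZ))$.
\end{notation}

\begin{lemma}\label{lem:comb}
Let $F$ be large. Let $\sigma:\cC\to\cS$ factor through a point of $V(F)$ or through some $BG_p$. Let $j:\cZ\times\A^1\to\cS$ be a family of morphisms $j_\epsilon$ with $j_0\cong\sigma|_\cZ$. Then there are $\epsilon\in F^*$ and $f:\cC\to\cS$ such that $f|_\cZ\cong j_\epsilon$, $f(\P^1_F-Z)\subset V$, and $E_f(-kZ)$ is globally generated.
\end{lemma}

\begin{proof}
Choose a coordinate $t$ with $\infty\notin Z$. There is a finite \'etale cover $C\to\A^1_F-Z$ on which $\sigma$ becomes a constant map $\xi$, and over which the two curves $g_1,g_2$ of Lemma \ref{lem:teeth}, with $g_i(0)=\xi$, are defined. In the first case $C$ is an extension of scalars, and in the second it is the $G_p$-torsor given by $\sigma$. The vectors $v_i=g_i'(0)$ form a frame of the pullback of $E_\sigma$ to $C$.

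Let $Q_1,Q_2\subset C$ be general hypersurface sections of large degree, defined over $F$. They are reduced and have many points on each geometric component of $C$. Moreover, the geometric points of $Q=Q_1\sqcup Q_2$ have distinct images in $\A^1_F$. This is because the pairs of distinct points of $C$ with the same image form a curve, while containing such a pair imposes two conditions on a hypersurface. We identify $Q$ with its image.

Let $A$ be the affine space over $F$ of functions on $Q$. Over $\overline F$ it has one coordinate $a_q$ for each geometric point $q$ of $Q$. Blow up $\cC\times A$ along the union of the loci $\{t=q,\ a_q=0\}$, which is defined over $F$. We obtain a flat family of curves $\cC_a$, with local equations
$$(t-q)s=a_q.$$
If all $a_q\ne0$, then $\cC_a=\cC$. The curve $\cC_0$ is a comb, with handle $\cC$ and with a tooth $\P^1_s$ attached at each $q$ by its point $s=0$. Define $\sigma':\cC_0\to\cS$ to be $\sigma$ on the handle and $g_i$ on the teeth over $Q_i$. This morphism is defined over $F$.

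Let $M$ classify the data $a\in A$, $\epsilon\in\A^1$ and $f:\cC_a\to\cS$, together with an isomorphism $f|_\cZ\cong j_\epsilon$. By \cite[Theorem 1.1]{Olsson}, $M$ is a quasi-separated algebraic stack, locally of finite type over $F$. An automorphism of $f$ which is trivial on $\cZ$ is trivial, because $\cC_a$ is connected and $\cS$ has finite unramified diagonal. So $M$ is an algebraic space. The comb gives a point $m_0\in M(F)$.

Fix a geometric point $q_0$ of $Q$. We claim that
\begin{equation}\label{eq:smooth}
(a_{q_0},\epsilon,f(\infty)):M_{\overline F}\to(\A^1\times\A^1\times\cS)_{\overline F}
\end{equation}
is smooth at $m_0$. Given infinitesimal deformations of $a$, $\epsilon$ and $f(\infty)$, the obstruction to deforming $f$ lies in
$$H^1(\cC_0,\sigma'^*T_\cS(-\cZ-\infty))=H^1(\P^1,E_\sigma(-kZ-\infty)).$$
The equality holds because the teeth are free. Near the tooth at $q\in Q_i$, the map $\sigma'$ is \'etale locally $g_i(s)$, and the same formula extends it to $\cC_a$. On the handle this reads
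$$g_i\Big(\frac{a_q}{t-q}\Big)=\xi+a_q\frac{v_i}{t-q}+O(a_q^2).$$
So changing the deformation of $a_q$ changes the obstruction by the corresponding multiple of the class of the principal part $v_i/(t-q)$.

It remains to see that these classes, for $q\ne q_0$, span $H^1$. By Serre duality, a linear form which kills them is a section $\theta$ of $E_\sigma^\vee\otimes\Omega^1_{\P^1}(kZ+\infty)$ such that the form $\langle\theta,v_i\rangle$ on $C$ vanishes on $Q_i-\{q_0\}$, for $i=1,2$. These forms vary in a finite dimensional space which does not depend on $Q$. As the degrees are large, both forms vanish identically, and $\theta=0$. This proves the claim.

In particular, $M$ is smooth at $m_0$. The component through $m_0$ has a dense open subset $M^\circ$, of finite type, on which $\epsilon$ and all $a_q$ are nonzero and \eqref{eq:smooth} is smooth. At a geometric point of $M^\circ$ the source curve is $\cC$, and the tangent space to the fiber of $\epsilon$ is $T_aA\oplus H^0(E_f(-kZ))$. So $E_f(-kZ)$ is generated at $\infty$ by its global sections. As a bundle on $\P^1$, it is then globally generated.

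It follows that the evaluation map $(\P^1_F-Z)\times M^\circ\to\cS_F$ is smooth. The inverse image of $\cS-V$ has codimension two, so it does not dominate $M^\circ$. Finally, $m_0$ lifts to a rational point of a scheme \'etale over $M$ \cite[II.6.4]{Knutson}. Since $F$ is large, rational points are dense in $M^\circ$, and a general one has the required properties.
\end{proof}

\begin{lemma}\label{lem:open}
Let $x\in V(\cK_F)$. There is $k\ge1$ such that $[x']=[x]$ for every $x'\in V(\cK_F)$ which agrees with $x$ in $S(\cO_F/z^k)$.
\end{lemma}

\begin{proof}
This is the argument of \cite{Kollar-local}. Put $K=\cK_F$. Apply Lemma \ref{lem:comb} over $K$, with $Z=\{0\}$, $n=k=1$, and with $\sigma$ and $j$ constant at $x$. We get a very free curve $h:\P^1_K\to V_K$ with $h(0)=x$. On the scheme of curves in $V_K$ which send $\infty$ to $h(\infty)$, evaluation at $0$ is smooth at $h$. Since $K$ is henselian, its image on rational points contains a $z$-adic neighborhood of $x$. All points of this neighborhood have the class of $h(\infty)$.
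\end{proof}

\begin{lemma}\label{lem:all}
If $F$ is large, every germ $x\in V(\cK_F)$ centered at a point $p\in S-V$ is null.
\end{lemma}

\begin{proof}
Put $G=G_p$ and $n=|G|$. Apply Lemma \ref{lem:torsor} to $\tau(x)$. We get a $G$-torsor on $\P^1_F-Z$ whose germ at $c\in Z$ is $\tau(x)$. Put $x_c=x$. For each other $b\in Z$, use Lemma \ref{lem:cyclic} to choose a null germ $x_b$, centered at $p$, whose torsor is the germ at $b$. Choose one $k$ which works in Lemma \ref{lem:open} for all the $x_b$, $b\in Z$. By Abhyankar's lemma, the torsor extends to $\cC$ and defines $\sigma:\cC\to BG\subset\cS$.

We now degenerate each $x_b$ to $\sigma$ by rescaling. Over the henselization at $b$, the stack $\cC$ is $[\Spec\cO_F[y]/\mu_n]$, where $y^n=z$. By Hensel's lemma, the total space of the torsor over $\cO_F[y]$ is the spectrum of $R\otimes_F\cO_F[y]$. Here $R$ is an \'etale $F$-algebra with an action of $G\times\mu_n$. The germ $x_b$ is given by an equivariant map from this space to $Y$. Its expansion is a $(G\times\mu_n)$-invariant series
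$$\sum_{i\ge1}w_iy^i,\qquad w_i\in R\otimes_\C\C^2.$$
There is no constant term, because $x_b$ is centered at $p$. Modulo $z^k$, the series $\sum\epsilon^iw_iy^i$ is invariant and polynomial in $\epsilon$. Taken over all $b$, these series define $j:\cZ\times\A^1\to\cS$ with $j_0\cong\sigma|_\cZ$. For $\epsilon\ne0$, the map $j_\epsilon$ at $b$ is the truncation of the reparametrized germ $x_b(\epsilon^nz)$.

Lemma \ref{lem:comb} gives $\epsilon\in F^*$ and a morphism $f:\P^1_F-Z\to V$, whose germ $f_b(z)$ agrees with $x_b(\epsilon^nz)$ in $S(\cO_F/z^k)$ for each $b\in Z$. By the choice of $k$, the germ $f_b(\epsilon^{-n}z)$ has the same class as $x_b$. So $f_b$ is null if and only if $x_b$ is. Hence $f_b$ is null for all $b\in Z-\{c\}$. By Lemma \ref{lem:glue}(2), $f_c$ is null, and so is $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dP}]
Let $F=\cK_{\C(U)}$, and view the generic point $\eta$ of $U$ as a point of $V(F)$. The surface $S$ is rational. Identify an open subset of $V$ with an open subset of $\A^2$, and choose a complex point $u$ in it. The line through $u$ and $\eta$ gives $f\in V(F(t))$ with $f(0)=u$ and $f(1)=\eta$.

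At a closed point $c$ of $\P^1_F$, either $f$ is defined as a map to $V$, or $f_c$ is centered at a point of $S-V$. The field $\kappa(c)$ is large, so in the second case $f_c$ is null by Lemma \ref{lem:all}. By Lemma \ref{lem:glue}(2), $[f]$ comes from $P(F)$. Lemma \ref{lem:glue}(1), applied at $0$ and at $1$, gives $[\eta]=[u]$ in $P(F)$, and then also in $P(\C(U))$. By Lemma \ref{lem:glue}(3), $U$ is $\A^1$-connected.
\end{proof}

\section{An example}

The following surfaces are variants of the example in \cite[\S4]{Zhu}.

\begin{proposition}\label{prop:example}
For all integers $d_1,d_2,d_3\ge2$, there is a smooth affine surface $U$ such that
\begin{enumerate}
\item $U$ has an $\A^1$-fibration over $\P^1$ with three fibers having no reduced component;
\item $U(\C)$ is homotopy equivalent to a wedge of four $2$-spheres;
\item $U$ is $\A^1$-connected if and only if $1/d_1+1/d_2+1/d_3>1$.
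\end{enumerate}
\end{proposition}

\begin{construction}
Start with the first projection of $\P^1\times\P^1$, the section $H=\P^1\times\{\infty\}$, and three fibers. On the $i$-th fiber $L$, blow up a point outside $H$ to get a curve $E_1$. For $j=1,\dots,d_i$, blow up $L\cap E_j$ to get $E_{j+1}$. Then $E_j$ has multiplicity $j$ in the fiber. Finally, blow up one general point on each of $E_{d_i}$ and $E_{d_i+1}$. Let $X$ be the resulting surface. Let $D$ be the union of the strict transforms of $H$, the three fibers and all the $E_j$, and put $U=X-D$.
\end{construction}

\begin{proof}[Proof of Proposition \ref{prop:example}]
The $i$-th special fiber of $U$ consists of two disjoint affine lines, of multiplicities $d_i$ and $d_i+1$. This gives (1), and (3) follows from Proposition \ref{prop:ruled}.

A complete curve in $U$ would miss $H$, so it would lie in a fiber of the second projection. But every component of such a fiber meets $D$. As $D$ is connected and not negative semidefinite, it follows from Nakai's criterion that $D$ supports an ample divisor. So $U$ is affine.

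The group $\pi_1(U)$ is generated by loops $\gamma_i$ around the three special fibers. They satisfy $\gamma_i^{d_i}=\gamma_i^{d_i+1}=1$, so $U$ is simply connected. A smooth affine surface has the homotopy type of a $2$-complex, so $U(\C)$ is homotopy equivalent to a wedge of $2$-spheres. Its Euler characteristic is $-1+6=5$, which gives (2).
\end{proof}

\end{document}
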